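\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\Me}{\mathcal M_{\mathrm{erg}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\glr}{\mathrm{GL}(d,\mathbb R)}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\vep}{\varepsilon}
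\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Lyapunov level sets without typicality]{Multifractal formalism for Lyapunov exponents\\ of H\"older cocycles without typicality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the topological entropy of every level set of the vector of Lyapunov exponents, for every H\"older $\glr$-cocycle over a one-sided transitive subshift of finite type and every fiber-bunched cocycle over a two-sided one. The entropy satisfies a variational principle over ergodic measures and is the maximum of finitely many Legendre transforms. For typical cocycles one transform suffices, which extends a theorem of Mohammadpour and Varandas to the boundary of the spectrum and to ergodic measures. The variational principle holds for all transitive $C^{1+\beta}$ repellers, with no bunching, domination or genericity assumption. For general H\"older cocycles over two-sided shifts, we show that both of its inequalities can fail.
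\end{abstract}
\maketitle

\section{Introduction}

Multifractal analysis measures the sets on which an asymptotic quantity takes a prescribed value. For Birkhoff averages of a continuous vector-valued function on a mixing subshift of finite type, the entropy of every level set is given by a variational principle and by the Legendre transform of the pressure (see \cite{BSS,FFW,FH}). No genericity of the function is needed, and boundary values are allowed.

We seek a theorem of the same scope for Lyapunov exponents. Let $T$ be a subshift of finite type, let $\A$ be a H\"older map from the shift space to $\glr$, and put $\A^n(x)=\A(T^{n-1}x)\cdots\A(x)$. For a matrix $g$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, write $\kappa(g)=(\log\sigma_1,\dots,\log\sigma_d)$. The \emph{level sets} and the \emph{Lyapunov spectrum} of $\A$ are
\[
E(\alpha)=\Big\{x:\lim_{n\to\infty}\tfrac1n\kappa(\A^n(x))=\alpha\Big\},
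\qquad
\vec L=\{\alpha\in\R^d:E(\alpha)\ne\emptyset\}.
\]

Under domination the problem is almost additive, and it was solved in \cite{BG,FH}. Without domination, Feng \cite{Fe} treated the top exponent of irreducible one-step cocycles, and D\'iaz, Gelfert and Rams \cite{DGR} treated generic elliptic one-step $\mathrm{SL}(2,\R)$-cocycles. B\'ar\'any, Jordan, K\"aenm\"aki and Rams \cite{BJKR} dealt with both exponents of strongly irreducible planar one-step cocycles, including ergodic measures and part of the boundary of $\vec L$. Typical one-step cocycles in any dimension were studied in \cite{Moh25,Moh23}, and recently in \cite{BM} with a view to Hausdorff dimension.

The closest work is that of Mohammadpour and Varandas \cite{MV}. It concerns fiber-bunched cocycles that are typical, that is, satisfy the pinching and twisting conditions of Bonatti and Viana \cite{BV}. For these, Park \cite{Pa} had proved that $\vec L$ is closed and convex. Theorem A of \cite{MV}, which addresses a problem of Breuillard and Sert \cite{BS}, states that for $\alpha$ in the interior of $\vec L$ the entropy of $E(\alpha)$ equals the Legendre transform of the singular value pressure. It also equals the supremum of the entropies of the invariant measures with mean exponents $\alpha$.

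Here we remove typicality and the restriction to the interior, and we replace invariant measures by ergodic ones. Over one-sided shifts, and hence for repellers, we remove fiber-bunching as well. In this generality $\vec L$ need not be convex, but it is a finite union of convex sets, each carrying a Legendre transform. Over two-sided shifts, bunching cannot simply be deleted: we construct a H\"older cocycle with a level set of positive entropy whose exponents are far from those of every ergodic measure.

The main new tool is a closing lemma for the orbits in $E(\alpha)$. Kalinin's periodic approximation \cite{Ka} and the dominated horseshoes of \cite{FS,CPZ} start from an ergodic measure and use recurrence to a Pesin set. A point of $E(\alpha)$ need not have any such recurrence. We replace it by a dimension count (Lemma \ref{lem:rank}): among boundedly many times along the orbit, some later time can be joined back to an earlier one without cancellation.

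For the lower bound we adapt several known ideas. Irreducibility yields connecting words \cite{Fe}. A reducible cocycle is studied through its irreducible factors \cite{FK}. Several exterior powers can be handled at once by a tensor product, as in \cite{BMo}. Irreducibility of a H\"older cocycle is understood as the absence of invariant subbundles with the same H\"older exponent, as in \cite{BGa}. We use these ideas without bounded distortion and without unstable holonomies.

Section \ref{sec:main} contains the statements. Sections \ref{sec:prel} and \ref{sec:dist} collect preliminaries and reduce the problem to one-sided shifts. The upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and the main theorems in Sections \ref{sec:A}--\ref{sec:D}.

\section{Statement of the main results}\label{sec:main}

\subsection{Setting}
Let $(\Sigma^+,T)$ and $(\Sigma,T)$ be the one-sided and two-sided subshifts defined by an irreducible $k\times k$ transition matrix, with the metric $d(x,y)=2^{-\min\{|i|:x_i\ne y_i\}}$. Let $\Me$ be the set of ergodic probability measures. The \emph{Lyapunov vector} of an invariant measure is $\chi(\mu)=\lim\frac1n\int\kappa(\A^n)\,d\mu$. We write $\htop$ for Bowen's topological entropy \cite{Bow73}, agree that $\htop(\emptyset)=\sup\emptyset=-\infty$, and set
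\[
H(\alpha)=\lim_{\vep\to0}\ \sup\big\{h_\mu(T):\mu\in\Me,\ |\chi(\mu)-\alpha|<\vep\big\}.
\]

A $\beta$-H\"older cocycle on $\Sigma$ is \emph{fiber-bunched} if $\|\A(x)\|\|\A(x)^{-1}\|<2^\beta$ for all $x$. We say that a H\"older cocycle on $\Sigma$ \emph{has stable holonomies} if there are $C>0$ and $\tau<1$ such that
\begin{equation}\label{eq:hol}
\|\A^{n+1}(y)^{-1}\A^{n+1}(x)-\A^{n}(y)^{-1}\A^{n}(x)\|\le C\tau^n\qquad(n\ge0)
\end{equation}
whenever $x_i=y_i$ for all $i\ge0$. Fiber-bunched cocycles and locally constant cocycles have this property. For a convex set $L$, we denote its relative boundary by $\partial L$.

\subsection{General statements}

\begin{maintheorem}\label{thmA}
Let $\A$ be any H\"older $\glr$-cocycle on $\Sigma^+$, or a H\"older cocycle on $\Sigma$ with stable holonomies. Then $\Me$ is a union of nonempty sets $\E_1,\dots,\E_r$, with $r\le\prod_{i=1}^d\binom di$, for which the following holds. Put
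\[
P_j(q)=\sup_{\mu\in\E_j}\big\{h_\mu(T)+\langle q,\chi(\mu)\rangle\big\},
\qquad L_j=\overline{\mathrm{conv}}\,\chi(\E_j).
\]
\begin{enumerate}
\item For every $\alpha\in\R^d$,
\[
\htop(E(\alpha))=H(\alpha)=\max_{1\le j\le r}\ \inf_{q\in\R^d}\big\{P_j(q)-\langle q,\alpha\rangle\big\}.
\]
\item The spectrum $\vec L$ equals $L_1\cup\dots\cup L_r$. It is the closure of the set of Lyapunov vectors of periodic orbits.
\item For every $\alpha$ in the open and dense subset $\vec L\setminus\bigcup_j\partial L_j$ of $\vec L$,
\begin{equation}\label{eq:exact}
\htop(E(\alpha))=\sup\big\{h_\mu(T):\mu\in\Me,\ \chi(\mu)=\alpha\big\}.
\end{equation}
\end{enumerate}
\end{maintheorem}

The measures in \eqref{eq:exact} give full mass to $E(\alpha)$. The sets $\E_j$ are defined in \eqref{eq:classes}.

\begin{rem}
Neither the maximum in (1) nor the exceptional set in (3) can be omitted, even on the full shift on $\{0,1\}$. For the one-step cocycle with values $\diag(e,1)$ and $\diag(1,e^2)$, the set $\vec L$ consists of the segments from $(\frac23,\frac23)$ to $(1,0)$ and to $(2,0)$. For $\A(x)=\diag(e^{2+|x_0-x_1|},e^{x_0})$, the vector $(2,\frac12)$ lies in $\vec L$ but is not the Lyapunov vector of an ergodic measure. We do not claim that the bound on $r$ is optimal.
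\end{rem}

Next we give conditions under which one piece suffices. For a word $w$, let $\|\A^{\wedge i}(w)\|$ be the maximum of $\|\A^{|w|}(x)^{\wedge i}\|$ over the cylinder $[w]$. Call $\A$ \emph{simultaneously quasi-multiplicative} if there are $c>0$ and $k_0$ such that any admissible words $w,w'$ can be joined by a word $J$ with $|J|\le k_0$ and
\begin{equation}\label{eq:qm}
\|\A^{\wedge i}(wJw')\|\ge c\,\|\A^{\wedge i}(w)\|\,\|\A^{\wedge i}(w')\|\qquad(1\le i\le d).
\end{equation}
Typical fiber-bunched cocycles over mixing shifts satisfy \eqref{eq:qm}, by \cite[Theorem E]{Pa}. This is all we use about typicality.

\begin{maintheorem}\label{thmB}
One can take $r=1$ in Theorem \ref{thmA} in each of the following cases:
\begin{itemize}
\item[(a)] $\A:\Sigma\to\glr$ is fiber-bunched and simultaneously quasi-multiplicative, for instance typical;
\item[(b)] $\A$ belongs to a certain residual subset of $C^\beta(\Sigma^+,\glr)$, where $\beta>0$ is arbitrary.
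\end{itemize}
Thus $\vec L$ is compact and convex, $\htop(E(\alpha))=\inf_q\{P_1(q)-\langle q,\alpha\rangle\}$ on all of $\vec L$, and \eqref{eq:exact} holds on the relative interior of $\vec L$. In case (a), moreover,
\begin{equation}\label{eq:pressure}
P_1(q)=\lim_{n\to\infty}\frac1n\log Z_n(q),\qquad
Z_n(q)=\sum_{|w|=n}\ \max_{x\in[w]}\ \prod_{i=1}^d\sigma_i(\A^n(x))^{q_i}.
\end{equation}
\end{maintheorem}

For typical cocycles, \eqref{eq:pressure} is \cite[Theorem B]{MV}. We include a short independent proof. The next result shows that Theorem \ref{thmA} is false for general H\"older cocycles on $\Sigma$.

\begin{maintheorem}\label{thmC}
For every $\beta>0$ there are $\lambda>0$ and $\beta$-H\"older cocycles $\A_0,\A_1$, with values in $\mathrm{SL}(2,\R)$ over the two-sided full shift on three symbols, such that the following holds at $\alpha=(\lambda,-\lambda)$.
\begin{enumerate}
\item For $\A_0$ one has $E(\alpha)=\emptyset$ and $H(\alpha)\ge\log2$. In particular, $\vec L$ is not closed.
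\item For $\A_1$ one has $\htop(E(\alpha))\ge\log 2$, while every ergodic measure has top exponent $0$ or $2\lambda$. In particular, $H(\alpha)=-\infty$.
\end{enumerate}
\end{maintheorem}

\subsection{Applications to smooth dynamical systems}
A \emph{repeller} is a locally maximal compact invariant set on which the derivative is uniformly expanding.

\begin{maintheorem}\label{thmD}
The conclusions of Theorem \ref{thmA} hold for:
\begin{itemize}
\item[(a)] the derivative cocycle on any transitive repeller of a $C^{1+\beta}$ map;
\item[(b)] the cocycle $Df|_{E^u}$ of any transitive $C^{1+\beta}$ Anosov diffeomorphism such that $E^u$ is $\beta$-H\"older and, for some $N$ and all $x$,
\begin{equation}\label{eq:anosov}
\|D_xf^N|_{E^u}\|\,\|(D_xf^N|_{E^u})^{-1}\|\,\|D_xf^N|_{E^s}\|^\beta<1.
\end{equation}
\end{itemize}
\end{maintheorem}

The corresponding results in \cite{MV} assume both bunching and typicality. We do not know whether \eqref{eq:anosov} can be dropped, since the examples in Theorem \ref{thmC} are not constructed as derivative cocycles.

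\section{Preliminaries}\label{sec:prel}

\subsection{Multilinear algebra}
For $\alpha\in\R^d$ with non-increasing entries, put
\[
\omega_i(\alpha)=\alpha_1+\dots+\alpha_i,\qquad \omega=\omega_1+\dots+\omega_d,\qquad
\Theta(\alpha)=\{i<d:\alpha_i>\alpha_{i+1}\}\cup\{d\}.
\]
Let $\rho(g)=g^{\wedge1}\otimes\dots\otimes g^{\wedge d}$. With Euclidean norms, $\log\|g^{\wedge i}\|=\omega_i(\kappa(g))$ and $\log\|\rho(g)\|=\omega(\kappa(g))$.

\begin{lem}\label{lem:squeeze}
Let $\alpha,\gamma$ have non-increasing entries and let $\Theta(\alpha)\subset\Theta\subset\{1,\dots,d\}$. If $\omega_i(\gamma)\le\omega_i(\alpha)+\vep$ for all $i$, and $\sum_{i\in\Theta}\omega_i(\gamma)\ge\sum_{i\in\Theta}\omega_i(\alpha)-\vep$, then $|\gamma-\alpha|\le2d^2\vep$.
\end{lem}

\begin{proof}
Put $\omega_0=0$. For $i\in\Theta\cup\{0\}$ we have $\omega_i(\gamma)\ge\omega_i(\alpha)-d\vep$. Between consecutive elements of this set, $\omega_i(\alpha)$ is affine in $i$ and $\omega_i(\gamma)$ is concave, so the inequality holds for all $i$. Hence $|\gamma_i-\alpha_i|\le(d+1)\vep$.
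\end{proof}

\subsection{Regular points and domination}

\begin{lem}\label{lem:reg}
Let $\A$ be a continuous $\glr$-cocycle over a map of a compact space, and let $x\in E(\alpha)$. Then $\frac1n\log|\A^n(x)v|$ converges to an entry of $\alpha$ for each $v\neq0$, and
\[
\max_{0\le s\le t\le n}|\kappa(\A^{t-s}(T^sx))-(t-s)\alpha|=o(n).
\]
\end{lem}

\begin{proof}
The deterministic Oseledets theorem \cite[Proposition 1.3]{Ru} gives the first assertion, and an orthonormal basis $(v_i)$ in which $v_i$ has growth rate $\alpha_i$. Let $\Lambda v_i=e^{\alpha_i}v_i$ and $Q_n=\A^n(x)\Lambda^{-n}$. Both $\|Q_n\|$ and $|\det Q_n|$ are $e^{o(n)}$, hence so is $\|Q_n^{-1}\|$. Now use $\A^{t-s}(T^sx)=Q_t\Lambda^{t-s}Q_s^{-1}$.
\end{proof}

We also use that domination implies almost additivity. Let $\mathcal G$ be a continuous $\glr$-cocycle over a continuous surjection $S$ of a compact metric space. If $\sigma_{i+1}(\mathcal G^n)/\sigma_i(\mathcal G^n)\le C\tau^n$ uniformly, with $\tau<1$, then
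\begin{equation}\label{eq:aa}
\sup_{m,n,y}\big|\omega_i\big(\kappa(\mathcal G^{m+n}(y))-\kappa(\mathcal G^{m}(y))-\kappa(\mathcal G^{n}(S^my))\big)\big|<\infty.
\end{equation}
This is \cite[Proposition 5.8]{Moh22} applied to $\mathcal G^{\wedge i}$ on the natural extension; see also \cite[Theorem A]{BGo}.

\subsection{Topological entropy of subsets}
Write $x|n=x_0\dots x_{n-1}$ and $[w]=\{x:x|n=w\}$ for a word $w$ of length $n$. For $Y\neq\emptyset$, $\htop(Y)$ is the infimum of those $s$ for which $Y$ has covers by cylinders $[w_i]$ with $\min|w_i|$ arbitrarily large and $\sum e^{-s|w_i|}\le1$. The entropy of a countable union is the supremum of the entropies. For compact invariant sets one recovers the usual topological entropy \cite{Bow73}. If a probability measure satisfies $\nu[w]\le e^{-h|w|+o(|w|)}$ uniformly in $w$, then $\htop(\supp\nu)\ge h$.

\section{Holonomies and distortion for linear cocycles}\label{sec:dist}

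\subsection{Reduction to one-sided shifts}\label{sec:red}
The left side of \eqref{eq:hol} is at most
\begin{equation}\label{eq:holbound}
C\,\|\A^n(y)^{-1}\|\,\|\A(T^nx)-\A(T^ny)\|\,\|\A^n(x)\|.
\end{equation}
H\"older continuity gives $\|\A^n(y)^{-1}\|\le C\prod_{l<n}\|\A(T^lx)^{-1}\|$, and the middle factor is $O(2^{-\beta n})$. So fiber-bunching implies \eqref{eq:hol}. The following reduction is standard (cf.\ \cite{BV}).

\begin{lem}
If $\A$ has stable holonomies, there is a H\"older map $Q:\Sigma\to\glr$ such that $Q(Tx)\A(x)Q(x)^{-1}$ depends only on $(x_i)_{i\ge0}$.
\end{lem}

\begin{proof}
Choose an admissible past for each symbol. Let $\phi(x)$ be obtained from $x$ by substituting the past chosen for $x_0$. By \eqref{eq:hol}, the maps $Q_n(x)=\A^n(\phi x)^{-1}\A^n(x)$ and their inverses converge uniformly at an exponential rate. Their H\"older constants grow at most exponentially. Comparing the limit $Q$ with $Q_n$, for $n$ a small multiple of $-\log d(x,y)$, shows that $Q$ is H\"older. Finally,
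\[
Q(Tx)\A(x)Q(x)^{-1}=\lim_n\A^n(\phi Tx)^{-1}\A^{n+1}(\phi x).\qedhere
\]
\end{proof}

This conjugacy changes $\kappa(\A^n)$ by a bounded amount. The projection $\Sigma\to\Sigma^+$ induces an entropy-preserving bijection of ergodic measures, and a subset of $\Sigma^+$ has the same entropy as its preimage. Hence it suffices to prove Theorem \ref{thmA} on $\Sigma^+$.

\emph{Until the end of Section \ref{sec:B}, cocycles are defined on $\Sigma^+$ and are $\beta$-H\"older for some $\beta>0$. We put $\theta=2^{-\beta}$.}

\subsection{Distortion along regular segments}
Let $V$ be a Euclidean space and $\B:\Sigma^+\to\GL(V)$ a cocycle. Let $\|\cdot\|_\beta$ be the sum of the supremum norm and the $\beta$-H\"older constant. For a word $w$ and $f:\Sigma^+\to V$, put
\[
\LL_wf(y)=\B^{|w|}(wy)f(wy)\ \text{ if }wy\in\Sigma^+,\qquad \LL_wf(y)=0\ \text{ otherwise}.
\]
Then $\LL_{ww'}=\LL_{w'}\LL_w$ and $\|\LL_wf\|_\beta\le e^{O(|w|)}\|f\|_\beta$. We identify vectors with constant functions. The next estimate is a variant of those in \cite{Ka}.

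\begin{lem}\label{lem:dist}
Given $\B$ and $\lambda\in\R$, there is $C$ with the following property. Suppose that $K\ge1$ and $\|\B^{t-s}(T^sx)\|\le e^{K+\lambda(t-s)}$ for $0\le s\le t\le n$. Then, for all $z,z'\in[x|n]$ and $0\le s\le t\le n$,
\begin{align}
\|\B^{t-s}(T^sz)\|&\le e^{CK+\lambda(t-s)},\label{eq:d1}\\
\|\B^t(z)-\B^t(z')\|&\le e^{CK+\lambda t}\,\theta^{n-t}\,d(T^nz,T^nz')^\beta.\label{eq:d2}
\end{align}
\end{lem}

\begin{proof}
Rescale so that $\lambda=0$. Write $\B(T^lz)=\B(T^lx)+R_l$, where $\|R_l\|\le\|\B\|_\beta\theta^{n-l}$. Choose $m=O(K)$ with $e^K\sum_{l<n-m}\|R_l\|\le1$. For $t\le n-m$, expanding the product gives
\[
\|\B^{t-s}(T^sz)\|\le e^K\prod_{s\le l<t}(1+e^K\|R_l\|)\le e^{K+1}.
\]
The last $m$ factors cost at most $e^{O(K)}$. This proves \eqref{eq:d1}. Inequality \eqref{eq:d2} follows from \eqref{eq:d1} and the identity
\begin{equation}\label{eq:tele}
\B^t(z)-\B^t(z')=\sum_{l<t}\B^{t-l-1}(T^{l+1}z)\big(\B(T^lz)-\B(T^lz')\big)\B^l(z'),
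\end{equation}
since $d(T^lz,T^lz')^\beta=\theta^{n-l}d(T^nz,T^nz')^\beta$.
\end{proof}

\section{Upper bound on the entropy of level sets}\label{sec:upper}

\begin{thm}\label{thm:upper}
Let $\alpha\in\vec L$ and $\delta>0$. There is a nonempty set $\W$ of words of a common length $\ell$ such that $\W^\N\subset\Sigma^+$,
\[
\tfrac1\ell\log\#\W\ge\htop(E(\alpha))-\delta,
\]
and every ergodic measure $\mu$ on $\bigcup_{s<\ell}T^s\W^\N$ satisfies $|\chi(\mu)-\alpha|<\delta$. In particular, $\htop(E(\alpha))\le H(\alpha)$, and $\alpha$ is a limit of Lyapunov vectors of periodic orbits.
\end{thm}

\subsection{A dimension count}
In the next lemma, $f_i$ will record the past of an orbit at a time $t_i$, and $\eta_i$ its future. The proof uses one-sidedness in an essential way: vectors coming from different pasts are moved by the same matrices once their futures agree.

\begin{lem}\label{lem:rank}
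Let $\B:\Sigma^+\to\GL(V)$ be a cocycle and $N=\dim V$. There is $C$ with the following property. Let $K\ge1$, and for $0\le i\le N$ let $f_i:\Sigma^+\to V$, $y_i\in\Sigma^+$ and $\eta_i\in V^*$ satisfy
\[
\|f_i\|_\beta\le e^K,\qquad|\eta_i|=1,\qquad|\eta_i(f_i(y_i))|\ge e^{-K}.
\]
Then there are $i<j$ and a word $J$ with $|J|\le CK$ and $|\eta_i(\LL_Jf_j(y_i))|\ge e^{-CK}$.
\end{lem}

\begin{proof}
Suppose that the conclusion fails for a large $C$. We show by induction on $m=1,\dots,N+1$ that there are a point $z$ and functions $g_1,\dots,g_m$, each of the form $\LL_Jf_j$ with $j>N-m$ and $|J|\le C_mK$, such that
\[
|g_1(z)\wedge\dots\wedge g_m(z)|\ge e^{-C_mK}.
\]
The constants $C_m$ depend only on $\B$ and the shift, and not on $C$. The case $m=N+1$ is a contradiction.

For $m=1$, take $g_1=f_N$ and $z=y_N$. Assume the claim for some $m\le N$, and let $i=N-m$. The function $g_1\wedge\dots\wedge g_m$ has H\"older norm at most $e^{O(K)}$. So its length is at least $\frac12e^{-C_mK}$ on a cylinder $[z|l]$ with $l=O(K)$. By transitivity, there is a word $w$ of length $O(K)$, beginning with $z|l$, such that $wy_i\in\Sigma^+$.

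Put $v_a=\LL_wg_a(y_i)=\B^{|w|}(wy_i)g_a(wy_i)$. The matrix here does not depend on $a$, and it and its inverse have norm at most $e^{O(K)}$. Hence, for some $C'$ independent of $C$,
\[
|v_1\wedge\dots\wedge v_m|\ge e^{-C'K},\qquad|v_a|\le e^{C'K},
\]
and each $\LL_wg_a$ has the form $\LL_Jf_j$ with $j>i$ and $|J|\le C'K$. If $C\ge C'$, our assumption gives $|\eta_i(v_a)|<e^{-CK}$ for all $a$. Contracting with $\eta_i$, we obtain
\[
|f_i(y_i)\wedge v_1\wedge\dots\wedge v_m|\ge e^{-K-C'K}-m\,e^{-CK+K+(m-1)C'K}\ge\tfrac12e^{-(C'+1)K},
\]
provided $C$ is large. The functions $f_i,\LL_wg_1,\dots,\LL_wg_m$ and the point $y_i$ complete the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
Let $\Theta=\Theta(\alpha)$, and let
\[
\B=\bigotimes_{i\in\Theta}e^{-\omega_i(\alpha)}\A^{\wedge i}
\]
act on a space of dimension $N$. Fix $h=\htop(E(\alpha))-\delta/3$ and an integer $R\ge3$ with $(\log k)/R<\delta/3$. We take $\vep>0$ small and then $n$ large, and put
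\[
K=\vep n,\qquad t_i=R^in\quad(0\le i\le N+1).
\]
Implied constants do not depend on $\vep$, $n$ or the points involved.

Let $G_n$ be the set of $x$ with $|\kappa(\A^{t-s}(T^sx))-(t-s)\alpha|\le K$ for all $0\le s\le t\le t_{N+1}$. By Lemma \ref{lem:reg}, every point of $E(\alpha)$ lies in $G_n$ for all large $n$. So some set $G=\bigcap_{n\ge n_0}G_n$ has $\htop(G)>h$. For $x\in G_n$ and such $s,t$, the definition of $\Theta$ gives
\begin{equation}\label{eq:gap}
\|\B^{t-s}(T^sx)\|=e^{O(K)},\qquad\sigma_2(\B^{t-s}(T^sx))\le e^{O(K)-\xi(t-s)}.
\end{equation}
Here $\xi\in(0,\beta\log2]$ is a constant, and $\sigma_2=0$ if $N=1$.

\smallskip\noindent\emph{Step 1: closing one orbit.}
Fix $x\in G$. Let $v$ be a unit vector most expanded by $\B^{t_{N+1}}(x)$. By \eqref{eq:gap}, $|\B^t(x)v|=e^{O(K)}$ for all $t\le t_{N+1}$. For $0\le i\le N$, let $y_i=T^{t_i}x$ and $f_i=\LL_{x|t_i}v$. Let $a_i$ be a unit vector most expanded by $\B^n(y_i)$, and let $\eta_i=\langle a_i,\cdot\rangle$. Lemma \ref{lem:dist} gives $\|f_i\|_\beta\le e^{O(K)}$. Also
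\[
e^{-O(K)}\le|\B^n(y_i)f_i(y_i)|\le e^{O(K)}|\eta_i(f_i(y_i))|+e^{O(K)-\xi n},
\]
so $|\eta_i(f_i(y_i))|\ge e^{-O(K)}$ when $\vep$ is small.

Apply Lemma \ref{lem:rank}, with a constant multiple of $K$, to obtain $i<j$ and $J$. Put
\[
u=x_{t_i}\dots x_{t_j-1}J,\qquad y=y_i,\qquad a=a_i.
\]
Since $\LL_uf_i(y)=\LL_Jf_j(y)\ne0$, the sequence $uy$ is admissible. For $z$ with the same first symbol as $y$, let $M_u(z)=\B^{|u|}(uz)$. We claim that
\begin{gather}
\|M_u(z)\|\le e^{O(K)},\qquad\|M_u(z)-M_u(z')\|\le e^{O(K)}d(z,z')^\beta,\label{eq:M1}\\
\|M_u(z)|_{a^\perp}\|\le e^{O(K)-\xi n},\label{eq:M2}\\
|\langle a,M_u(y)a\rangle|\ge e^{-O(K)}.\label{eq:M3}
\end{gather}
To get \eqref{eq:M1}, apply Lemma \ref{lem:dist} to the orbit segment of $y$ of length $t_j-t_i$, and use $|J|=O(K)$. Since $t_j-t_i\ge2n$, the same lemma gives $\|\B^n(uz)-\B^n(y)\|\le e^{O(K)}\theta^n$. With \eqref{eq:gap}, and \eqref{eq:d1} for the remaining factors, this yields \eqref{eq:M2}. Finally, $|\langle a,M_u(y)f_i(uy)\rangle|\ge e^{-O(K)}$ and $|f_i(uy)|\le e^{O(K)}$. Splitting $f_i(uy)$ along $a$ and $a^\perp$ gives \eqref{eq:M3}.

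\smallskip\noindent\emph{Step 2: counting.}
Step 1 assigns a pair $(i,j)$ to each $x\in G$. For all large $n$, there is a pair whose points have at least $e^{ht_j}$ distinct prefixes $x|t_j$. Otherwise, for infinitely many $n$, these prefixes would give a cover of $G$ with $\sum e^{-s|w|}\le(N+1)^2e^{-(s-h)n}$ for every $s>h$, contrary to $\htop(G)>h$.

Fix such a pair, and one point $x$ for each prefix. Let $m=\lceil C_1K\rceil$, where $C_1$ is a large constant. For small $\vep$ we have $m\le n$. Sort the chosen points according to $x|t_i$, $J$, $y|m$ and the dyadic cube of side $2^{-m}$ containing $a$. There are at most $k^{t_i}e^{O(K)}$ classes.

Let $\W$ be the set of words $u$ from a largest class, and write $a_u$ for the corresponding vectors. These words are distinct, have the same length $\ell\le t_j+O(K)$, and all begin with the common word $y|m$. So they can be freely concatenated, and
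\[
\tfrac1\ell\log\#\W\ge h-(\log k)/R-O(\vep).
\]
For $C_1$ large, \eqref{eq:M1} and \eqref{eq:M3} give
\begin{equation}\label{eq:M4}
|\langle a_{u'},M_u(z)a_u\rangle|\ge e^{-O(K)}\qquad(u,u'\in\W,\ z\in[u']).
\end{equation}

\smallskip\noindent\emph{Step 3: exponents.}
Consider the cones $\mathcal C_u=\{b:|\langle a_u,b\rangle|\ge e^{-\xi n/2}|b|\}$. If $0\ne b\in\mathcal C_u$ and $z\in[u']$, then \eqref{eq:M2} gives
\[
M_u(z)b=\langle a_u,b\rangle\big(M_u(z)a_u+b'\big),\qquad|b'|\le e^{O(K)-\xi n/2}.
\]
For small $\vep$, it follows from \eqref{eq:M1} and \eqref{eq:M4} that $M_u(z)b\in\mathcal C_{u'}$ and
\[
|\langle a_{u'},M_u(z)b\rangle|\ge e^{-O(K)}|\langle a_u,b\rangle|.
\]
By iteration, $\|\B^{l\ell}\|\ge e^{-lO(K)}$ on $\W^\N$ for all $l$. Every ergodic measure as in the statement gives positive mass to $\W^\N$, so it satisfies
\[
\sum_{i\in\Theta}\omega_i(\chi(\mu))\ge\sum_{i\in\Theta}\omega_i(\alpha)-O(\vep).
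\]
On the other hand, \eqref{eq:d1} for $\A^{\wedge i}$ and submultiplicativity give $\omega_i(\chi(\mu))\le\omega_i(\alpha)+O(\vep)$ for every $1\le i\le d$. By Lemma \ref{lem:squeeze}, $|\chi(\mu)-\alpha|=O(\vep)$.

For the last assertions of the theorem, take the average of the first $\ell$ shifts of the uniform Bernoulli measure on $\W^\N$, and take a periodic point $uuu\dots$. \qed

\section{Irreducible factors and the lower bound}\label{sec:lower}

\subsection{Irreducible factors}
Call a cocycle \emph{irreducible} if it has no invariant $\beta$-H\"older subbundle other than the zero bundle and the whole bundle. Choose a maximal chain
\[
0=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_p
\]
of $\beta$-H\"older subbundles invariant under $\rho(\A)$. Then $p\le\prod_i\binom di$. Since cylinders are open and closed, $U_j\cap U_{j-1}^\perp$ has a global $\beta$-H\"older orthonormal frame. In this frame, the action on $U_j/U_{j-1}$ is an irreducible $\beta$-H\"older cocycle $\B_j$, and
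\begin{equation}\label{eq:factor}
\log\|\B_j^n(x)\|\le\omega(\kappa(\A^n(x))).
\end{equation}

Put $\lambda_j(\mu)=\lim\frac1n\int\log\|\B_j^n\|\,d\mu$. For ergodic $\mu$, it is a standard consequence of Oseledets' theorem that the exponents of a block triangular cocycle are those of its diagonal blocks taken together. So each $\lambda_j(\mu)$ is an exponent of $\rho(\A)$, and the sets
\begin{equation}\label{eq:classes}
\E_j=\{\mu\in\Me:\lambda_j(\mu)=\omega(\chi(\mu))\}
\end{equation}
cover $\Me$.

\begin{lem}\label{lem:connect}
Let $\B$ be irreducible and $M\ge1$. There are $k_1$ and $c>0$ such that, whenever $\|f\|_\beta\le M$, $\sup|f|\ge1$, $y\in\Sigma^+$ and $|\eta|=1$, some word $J$ with $|J|\le k_1$ satisfies $|\eta(\LL_Jf(y))|\ge c$.
\end{lem}

\begin{proof}
Given such an $f$, let $U(y)$ be the span of the vectors $\LL_Jf(y)$ over all words $J$, including the empty word. Then $\B(y)U(y)\subset U(Ty)$. The set where $\dim U$ is maximal is therefore nonempty, open and forward invariant. The forward images of any cylinder cover $\Sigma^+$, so $\dim U$ is constant. Thus $U$ is a nonzero invariant subbundle, locally spanned by independent $\beta$-H\"older sections. By irreducibility it is the whole bundle.

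Hence each triple $(f,y,\eta)$ has a word $J$ with $\eta(\LL_Jf(y))\ne0$. This condition is open when $f$ is given the uniform topology. The set of triples is compact by the Arzel\`a--Ascoli theorem, and the lemma follows.
\end{proof}

The next lemma supplies functions with bounded H\"older norm. It is our substitute for bounded distortion.

\begin{lem}\label{lem:tame}
Let $\lambda$ be the top exponent of a cocycle $\B$ for $\mu\in\Me$, and let $\vep>0$. There is $M$ such that, for every $n$ and all $x$ in a set of measure at least $\frac12$, some vector $v$ satisfies
\[
|v|\le Me^{-(\lambda-\vep)n},\qquad|\B^n(x)v|=1,\qquad\|\LL_{x|n}v\|_\beta\le M.
\]
\end{lem}

\begin{proof}
Rescale so that $\lambda=0$. Take $C$ from Lemma \ref{lem:dist}, and decrease $\vep$ so that $e^{(C+1)\vep}\theta<1$. Apply Oseledets' theorem and Lemma \ref{lem:reg} to the inverse cocycle over the natural extension. We obtain $M_0\ge e$ and a set of measure at least $\frac12$, each point $\hat x$ of which has a unit vector $b$ with
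\[
|\B^{-s}(\hat x)b|\le M_0e^{\vep s},\qquad\|\B^{s-t}(T^{-s}\hat x)\|\le M_0e^{\vep s}\qquad(0\le t\le s).
\]
Let $x\in\Sigma^+$ be the projection of $T^{-n}\hat x$, and let $v=\B^{-n}(\hat x)b$. Then $|\B^l(x)v|\le M_0e^{\vep(n-l)}$ for $l\le n$. Apply Lemma \ref{lem:dist} to the segment from time $l$ to time $n$, with $K=\log M_0+\vep(n-l)$. This gives
\[
\|\B^{t-l-1}(T^{l+1}z)\|\le M_0^Ce^{C\vep(n-l)}\qquad(l<t\le n,\ z\in[x|n]).
\]
Now apply \eqref{eq:tele} to $v$, with $z'=x$. The $l$-th term is $O((e^{(C+1)\vep}\theta)^{n-l})$. So $|\B^t(z)v|\le M_1e^{\vep(n-t)}$ for all $z\in[x|n]$ and $t\le n$. With this bound, apply \eqref{eq:tele} again, with $t=n$ and arbitrary $z,z'\in[x|n]$, to get
\[
|\B^n(z)v-\B^n(z')v|\le M_2\,d(T^nz,T^nz')^\beta.
\]
The constants $M_1,M_2$ do not depend on $n$ or $\hat x$.
\end{proof}

\subsection{Building orbits backwards}
Fix $j$ with $\E_j\ne\emptyset$, and put $\B=\B_j$. Let $\Delta_j\subset\R^{d+1}$ be the closed convex hull of $\{(\chi(\mu),h_\mu(T)):\mu\in\E_j\}$. It is compact and projects onto $L_j$. We build orbits by adding words on the left, which does not change the matrices already chosen.

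\begin{defn}
A \emph{state} is a pair $(y,\eta)$, where $y\in\Sigma^+$ and $\eta$ is a unit covector on the space on which $\B$ acts. For $\alpha\in L_j$, an \emph{$(n,\alpha,\vep)$-predecessor} of $(y,\eta)$ is a state $(z,\eta\B^n(z)/|\eta\B^n(z)|)$ such that $T^nz=y$ and
\[
\omega_i(\kappa(\A^n(z)))\le n(\omega_i(\alpha)+\vep)\quad(1\le i\le d),\qquad
\log|\eta\B^n(z)|\ge n(\omega(\alpha)-\vep).
\]
\end{defn}

By \eqref{eq:factor} and Lemma \ref{lem:squeeze}, such a predecessor satisfies
\begin{equation}\label{eq:pred}
|\kappa(\A^n(z))-n\alpha|\le2d^2\vep n.
\end{equation}
Predecessors compose. Successive steps of lengths $n_l$ form one step of length $\sum n_l$, whose parameters $\alpha$ and $\vep$ are the averages of those of the individual steps, weighted by the $n_l$.

\begin{prop}\label{prop:pred}
For every $\vep>0$ there is $n_0$ such that, for all $n\ge n_0$ and $(\alpha,h)\in\Delta_j$, every state has at least $e^{n(h-\vep)}$ distinct $(n,\alpha,\vep)$-predecessors.
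\end{prop}

\begin{proof}
By taking a finite net in $\Delta_j$, it suffices to treat one convex combination of points $(\chi(\mu),h_\mu(T))$ with $\mu\in\E_j$. By composing steps with lengths proportional to the weights, it suffices to treat one such point $(\alpha,h)$.

Take $M$ from Lemma \ref{lem:tame}, where $\lambda=\omega(\alpha)$, and then $k_1,c$ from Lemma \ref{lem:connect}. Let $m=n-k_1$ be large. By Lemma \ref{lem:reg} and the Shannon--McMillan--Breiman theorem, on a set of measure at least $\frac14$ the conclusion of Lemma \ref{lem:tame} holds at time $m$, together with
\[
\mu[x|m]\le e^{-m(h-\vep)},\qquad\max_{0\le s\le t\le m}|\kappa(\A^{t-s}(T^sx))-(t-s)\alpha|\le\vep m.
\]
This set gives at least $\frac14e^{m(h-\vep)}$ words $w=x|m$. By \eqref{eq:d1}, $\omega_i(\kappa(\A^m))\le m(\omega_i(\alpha)+O(\vep))$ on each $[w]$.

Given a state $(y,\eta)$, apply Lemma \ref{lem:connect} to $f=\LL_wv$. We obtain $J$ such that $wJy\in\Sigma^+$ and
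\[
|\eta\B^{|wJ|}(wJy)|\ge c/|v|\ge cM^{-1}e^{m(\omega(\alpha)-\vep)}.
\]
Add $k_1-|J|$ admissible symbols on the left. For large $n$, the resulting point defines an $(n,\alpha,O(\vep))$-predecessor. Each point arises from at most $k_1+1$ words $w$. The constants in $O(\vep)$ do not depend on $\vep$, so the proposition follows.
\end{proof}

We use the following random construction twice. Let $0=t_0<t_1<\cdots$ satisfy $t_{l+1}/t_l\to1$. Start from any state. For $l=m,m-1,\dots,1$, choose a predecessor of length $t_l-t_{l-1}$ uniformly from a set of at least $N_l$ candidates, which may depend on the previous choices. Let $\nu_m$ be the law of the final point. Distinct candidates add distinct words, so $\nu_m[w]\le(N_1\cdots N_l)^{-1}$ whenever $|w|=t_l$ and $l\le m$. Every weak limit $\nu$ of these laws, as $m\to\infty$, obeys the same bounds. Therefore
\begin{equation}\label{eq:mass}
\htop(\supp\nu)\ge\liminf_{l\to\infty}t_l^{-1}\log(N_1\cdots N_l).
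\end{equation}

\begin{prop}\label{prop:lower}
If $(\alpha,h)\in\Delta_j$, then $E(\alpha)\ne\emptyset$ and $\htop(E(\alpha))\ge h$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:pred}, there are $n_0$ and $\vep_l\to0$ such that, with $n_l=n_0+l$, every state has at least $N_l=e^{n_l(h-\vep_l)}$ distinct $(n_l,\alpha,\vep_l)$-predecessors. Use these as candidates, with $t_l=n_1+\dots+n_l$. By composition and \eqref{eq:pred}, the closed condition
\[
|\kappa(\A^{t_l}(x))-t_l\alpha|\le2d^2\sum_{s\le l}\vep_sn_s
\]
holds on $\supp\nu_m$ for $m\ge l$, and hence on $\supp\nu$. Its right side is $o(t_l)$. Since $t_{l+1}/t_l\to1$ and $\kappa(\A^{t+1})-\kappa(\A^t)$ is bounded, $\supp\nu\subset E(\alpha)$. Now apply \eqref{eq:mass}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

Choose any subfamily of nonempty sets \eqref{eq:classes} that covers $\Me$, and relabel it $\E_1,\dots,\E_r$. The proof works for every such choice.

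\subsection{Items (1) and (2)}
Let $H_j(\alpha)=\max\{h:(\alpha,h)\in\Delta_j\}$ on $L_j$, and let $H_j=-\infty$ elsewhere. This function is concave and upper semicontinuous, and $P_j(q)=\sup_\alpha\{H_j(\alpha)+\langle q,\alpha\rangle\}$. By convex duality, $H_j(\alpha)=\inf_q\{P_j(q)-\langle q,\alpha\rangle\}$ for all $\alpha$.

Every sequence of ergodic measures has a subsequence in a single $\E_j$, so $H\le\max_jH_j$. With Proposition \ref{prop:lower} and Theorem \ref{thm:upper}, this gives
\[
H(\alpha)\le\max_jH_j(\alpha)\le\htop(E(\alpha))\le H(\alpha).
\]
This proves (1) and $\vec L=\bigcup_jL_j$. Density of the periodic Lyapunov vectors is part of Theorem \ref{thm:upper}.

\subsection{Item (3)}
Each $\partial L_j$ is closed and nowhere dense in $L_j$, hence in $\vec L$. Fix $\alpha\in\vec L\setminus\bigcup_j\partial L_j$ and $h<H(\alpha)$. The supremum in \eqref{eq:exact} is at most $H(\alpha)$, so it suffices to show that it is at least $h$. We do this by choosing each added word so as to correct the accumulated error.

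\smallskip\noindent\emph{Step 1: local structure of the spectrum.}
Put $\Theta=\Theta(\alpha)$ and $F=\{\gamma:\gamma_i=\gamma_{i+1}\text{ for all }i\notin\Theta\}$. If $\alpha\in L_l$ and $i\notin\Theta$, then $\gamma_i-\gamma_{i+1}$ is nonnegative on $L_l$ and vanishes at a point of the relative interior. Hence $L_l\subset F$. So a neighborhood of $\alpha$ in $\vec L$ lies in $F$.

Choose $j$ with $H_j(\alpha)=H(\alpha)$. Let $W\subset F$ be the linear space parallel to the affine hull of $L_j$, and let $\Pi$ be the orthogonal projection onto $W$. Since $W\subset F$, the vector $\Pi\gamma$ is a linear function of $(\omega_i(\gamma))_{i\in\Theta}$.

Let $g$ be the least positive gap $\alpha_i-\alpha_{i+1}$, with $g=1$ if there is none. A concave function is continuous on the relative interior of its domain. So we can choose $0<\delta\le g/8$ such that
\[
D=\{\gamma\in\alpha+W:|\gamma-\alpha|\le\delta\}\subset L_j,\qquad H_j>h\text{ on }D,
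\]
and every point of $\vec L$ within distance $2\delta$ of $\alpha$ lies in $F$. Take $0<\vep\le\delta/(8d^2)$, and fix $n\ge n_0$ as in Proposition \ref{prop:pred}.

\smallskip\noindent\emph{Step 2: a dominated subsystem.}
Consider infinite sequences of states in which each state is an $(n,\gamma,\vep)$-predecessor of the next, for some $\gamma\in D$ depending on the step. Let $Y$ be the set of points occurring in the first state of such a sequence. Every state has predecessors, so by compactness $Y$ is nonempty and compact, and $T^nY=Y$. For $z\in Y$ and $l\ge1$, composition gives $\bar\gamma\in D$ with
\begin{equation}\label{eq:Y}
\begin{gathered}
|\kappa(\A^{ln}(z))-ln\bar\gamma|\le ln\delta/4,\\
\log\|\B_j^{ln}(z)\|\ge\omega(\kappa(\A^{ln}(z)))-ln(d+1)\vep.
\end{gathered}
\end{equation}

We claim that
\begin{equation}\label{eq:inW}
\mu\in\Me,\ \mu(Y)>0\quad\Longrightarrow\quad\chi(\mu)\in\alpha+W.
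\end{equation}
Indeed, $|\chi(\mu)-\alpha|<2\delta$ by \eqref{eq:Y}. So $\chi(\mu)\in F$, and its nonzero gaps exceed $g/2$. The exponents of $\rho(\A)$ are the sums $\sum_i\sum_{a\in I_i}\chi_a(\mu)$, where $I_i\subset\{1,\dots,d\}$ has $i$ elements. Each of them either equals $\omega(\chi(\mu))$ or is smaller by more than $g/2$. One of them is $\lambda_j(\mu)$, which by \eqref{eq:Y} is within $(d+1)\vep<g/2$ of $\omega(\chi(\mu))$. Thus $\mu\in\E_j$, which proves \eqref{eq:inW}.

By \eqref{eq:Y}, the cocycle $\A^n$ over $(Y,T^n)$ is dominated at each index of $\Theta\setminus\{d\}$. Put $S_l(z)=\Pi(\kappa(\A^{ln}(z))-ln\alpha)$. By \eqref{eq:aa} and the additivity of $\log|\det|$, there is $C_0$ such that
\[
|S_{l+l'}(z)-S_l(z)-S_{l'}(T^{ln}z)|\le C_0\qquad(z\in Y).
\]

\smallskip\noindent\emph{Step 3: correcting the error.}
Fix $m$ with $mn\delta\ge4C_0$. Start at the first state of an infinite sequence as in Step 2, and call its point $z^{(0)}$. Given the state with point $z^{(a)}$, put $s_a=S_{am}(z^{(a)})$, and let
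\[
\gamma=\alpha-\delta s_a/|s_a|\qquad(\gamma=\alpha\text{ if }s_a=0).
\]
Take $m$ successive random $(n,\gamma,\vep)$-predecessors, and call the resulting point $z^{(a+1)}$. It lies in $Y$. By \eqref{eq:pred},
\[
|s_{a+1}-s_a-mn(\gamma-\alpha)|\le mn\delta/4+C_0\le mn\delta/2.
\]
So $|s_{a+1}|\le\big||s_a|-mn\delta\big|+mn\delta/2$, and $|s_a|\le2mn\delta$ by induction. Since $T^{bmn}z^{(a)}=z^{(a-b)}$, we get $|S_{bm}(z^{(a)})|\le5mn\delta$ for $b\le a$. Every weak limit of the laws of $z^{(a)}$ is therefore supported on the compact set
\[
Z=\{z\in Y:|S_{bm}(T^{amn}z)|\le5mn\delta\text{ for all }a,b\ge0\}.
\]
By \eqref{eq:mass}, $\htop(Z)\ge h-\vep$. Also $T^{mn}Z\subset Z$. The variational principle on $\bigcup_{t<mn}T^tZ$ gives an ergodic measure $\mu$ with $h_\mu(T)\ge h-2\vep$ and $\mu(Z)>0$. The definition of $Z$ gives $\Pi(\chi(\mu)-\alpha)=0$. By \eqref{eq:inW}, $\chi(\mu)=\alpha$. Since $\vep$ is arbitrarily small, the proof is complete. \qed

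\section{Proof of Theorem \ref{thmB}}\label{sec:B}

By Section \ref{sec:A}, we may take $r=1$ as soon as one of the sets \eqref{eq:classes} is all of $\Me$. Call a nonempty finite set of ergodic measures, with arithmetic mean $\bar\mu$, \emph{compatible} if there are ergodic measures $\nu_n\to\bar\mu$ with $\liminf\omega(\chi(\nu_n))\ge\omega(\chi(\bar\mu))$.

\begin{lem}\label{lem:one}
If every nonempty finite set of periodic measures is compatible, then $\E_j=\Me$ for some $j$.
\end{lem}

\begin{proof}
Suppose not, and choose an ergodic $\mu_j\notin\E_j$ for each $1\le j\le p$. We may take $\mu_j$ periodic. Indeed, for small $c>0$ all exponents of $c\B_j$ lie below those of $\A$. So Theorem \ref{thm:upper}, or \cite{Ka}, applied to $\A\oplus c\B_j$ approximates $\chi(\mu_j)$ and $\lambda_j(\mu_j)$ simultaneously by periodic data.

Take $\bar\mu$ and $\nu_n$ for the set $\{\mu_1,\dots,\mu_p\}$. Passing to a subsequence, all $\nu_n$ lie in one $\E_j$. By subadditivity $\lambda_j$ is upper semicontinuous, so $\lambda_j(\bar\mu)\ge\omega(\chi(\bar\mu))$. But $\omega\circ\chi-\lambda_j$ is affine, nonnegative, and positive at $\mu_j$. This is a contradiction.
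\end{proof}

\subsection{Quasi-multiplicative cocycles}
For a fiber-bunched cocycle, the oscillation of $\kappa(\A^n)$ on cylinders of length $n$ is bounded independently of $n$ \cite[Lemma 3.10]{Pa}. This property and \eqref{eq:qm} pass to the one-sided cocycle of Section \ref{sec:red}.

\begin{lem}\label{lem:qm}
In case (a), let $\W_n$ be nonempty sets of admissible words of length $\ell_n\to\infty$. Suppose that $\ell_n^{-1}\log\#\W_n\to h$, and that $\ell_n^{-1}\kappa(\A^{\ell_n})\to\alpha$ uniformly on their cylinders. Let $Y_n$ consist of all shifts of the admissible sequences $w_1J_1w_2J_2\cdots$ with $w_l\in\W_n$ and $|J_l|\le k_0$. Then there are ergodic measures $\nu_n$ on $Y_n$ with $\chi(\nu_n)\to\alpha$ and $h_{\nu_n}(T)\to h$.
\end{lem}

\begin{proof}
By counting and submultiplicativity, all invariant measures $\nu$ on $Y_n$ satisfy
\begin{equation}\label{eq:qmup}
h_\nu(T)\le h+o(1),\qquad\omega_i(\chi(\nu))\le\omega_i(\alpha)+o(1)\quad(1\le i\le d),
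\end{equation}
as $n\to\infty$. Iterating \eqref{eq:qm} assigns to each $(w_1,\dots,w_m)\in\W_n^m$ a word $w_1J_1\cdots w_m$ of $Y_n$, along which $\rho(\A)$ has norm at least $e^{m\ell_n(\omega(\alpha)-o(1))}$. A proportion at least $(k_0+1)^{-m}$ of the tuples share the same lengths $|J_l|$, and these give distinct words of equal length. So the subadditive pressure of $(\log\|\rho(\A^t)\|)_t$ on $Y_n$ is at least $h+\omega(\alpha)-o(1)$.

By the subadditive variational principle \cite{CFH} and ergodic decomposition, this pressure is the supremum of $h_\nu(T)+\omega(\chi(\nu))$ over ergodic $\nu$ on $Y_n$. Nearly maximizing measures make every inequality in \eqref{eq:qmup} an asymptotic equality.
\end{proof}

Given finitely many periodic orbits with mean measure $\bar\mu$, take a word of length $n$ from each, and join these words by \eqref{eq:qm} into one word $w$. Then $|w|^{-1}\kappa(\A^{|w|})\to\chi(\bar\mu)$ on $[w]$. Apply Lemma \ref{lem:qm} with $\W_n=\{w\}$. The invariant measures on $Y_n$ converge to $\bar\mu$, so the given set is compatible. Lemma \ref{lem:one} gives $r=1$.

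To prove \eqref{eq:pressure}, choose a point $x_w$ in each cylinder of length $n$, and sort the words by the unit cube containing $\kappa(\A^n(x_w))$. There are $O(n^d)$ classes. Take the class contributing most to $Z_n(q)$, and pass to a subsequence. This gives sets as in Lemma \ref{lem:qm} with
\[
\limsup_n\tfrac1n\log Z_n(q)=h+\langle q,\alpha\rangle\le P_1(q).
\]
Conversely, for $\mu\in\Me$, Jensen's inequality gives
\[
-\sum_{|w|=n}\mu[w]\log\mu[w]+\int\langle q,\kappa(\A^n)\rangle\,d\mu\le\log Z_n(q).
\]
Hence $P_1(q)\le\liminf\frac1n\log Z_n(q)$. This proves case (a).

\subsection{Generic cocycles}
A single measure is always compatible. Fix distinct periodic measures $\mu_1,\dots,\mu_m$, with $m\ge2$ and mean $\bar\mu$. Fix $s\in\N$ and a metric for the weak topology. Let $\mathcal O$ be the set of cocycles for which some periodic measure $\nu$ within $1/s$ of $\bar\mu$ satisfies $\omega(\chi(\nu))>\omega(\chi(\bar\mu))-1/s$. This set is open, and there are countably many such sets. By Lemma \ref{lem:one}, it remains to show that $\mathcal O$ is dense.

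Represent the orbits by periodic words $p_1,\dots,p_m$ of a common length $\ell$, and choose connecting words $J_l$. Let $\nu_n$ be the periodic measure given by the word $p_1^nJ_1\cdots p_m^nJ_m$, so that $\nu_n\to\bar\mu$. Indices are taken modulo $m$.

For a large fixed $N$, put $u_l=p_{l-1}^NJ_{l-1}p_l^N$. A sufficiently long word occurs in at most one of the $m$ orbits. So the cylinders $[u_l]$ are disjoint and miss these orbits. For the same reason, when $n$ is large, each occurrence of $u_l$ in the orbit of $\nu_n$ lies at a distance bounded independently of $N$ from the obvious one. The sequence $\cdots p_{l-1}p_{l-1}J_{l-1}p_lp_l\cdots$ is not periodic, so for large $N$ there is exactly one occurrence per period.

For $g=(g_1,\dots,g_m)$ close to the identity, let $\A_g=\A g_l$ on $[u_l]$ and $\A_g=\A$ elsewhere. This is a $C^\beta$-small perturbation, and it does not change $\chi(\bar\mu)$. Its return matrix on the orbit of $\nu_n$ is $M_mg_m\cdots M_1g_1$, where $M_l$ is the product of $\A$ between the visits to $[u_l]$ and $[u_{l+1}]$. Apply \eqref{eq:d2} to $\rho(\A)$, with $x=p_lp_l\cdots$, $K=o(n)$ and $t=\lfloor(1-\vep)n\ell\rfloor$. The other factors of $M_l$ cost $e^{O(\vep n)}$. Letting $\vep\to0$ gives
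\[
\log\|\rho(M_l)\|\ge n\ell\,\omega(\chi(\mu_l))-o(n).
\]

The polynomial $\tau_n(g)=\tr\rho(M_mg_m\cdots M_1g_1)$ has degree bounded independently of $n$. Take singular value decompositions $M_l=O_lD_lO_l'$. At the orthogonal matrices $g_l=(O_{l-1}O_l')^{-1}$,
\[
\tau_n(g)=\tr\rho(D_m\cdots D_1)\ge\prod_l\|\rho(M_l)\|.
\]
All norms on a finite-dimensional space of polynomials are equivalent. So any fixed neighborhood of the identity contains a $g$ with $|\tau_n(g)|\ge c\prod_l\|\rho(M_l)\|$, where $c>0$ does not depend on $n$. The spectral radius is at least the modulus of the trace divided by the dimension. Hence $\A_g\in\mathcal O$ for large $n$. This proves case (b). \qed

\section{Proof of Theorem \ref{thmC}}\label{sec:C}

As in \cite{BoV,Bu}, we use exponentially small shears to cancel the expansion of long hyperbolic stretches. Our shears depend on both the past and the future, and they come from solving a three-term recurrence.

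\subsection{Construction}
Let $\Sigma=\{0,1,*\}^\Z$, $M\ge\max\{16,2^{8\beta}\}$, $\lambda=\log M$ and $\iota\in\{0,1\}$. Given $x\in\Sigma$, call $s\in\Z$ a \emph{marker} if $x_s=*$. Let $s^-<s<s^+$ be the neighboring markers, and let $n^\pm=|s^\pm-s|$. If a neighbor is missing, the corresponding gap is infinite and the corresponding term below is omitted. Call $s$ \emph{tuned} if $n^+=n^-+\iota<\infty$, and a \emph{defect} otherwise.

Let $\psi$ be the bounded function on markers such that $\psi=1$ at defects and
\[
\psi(s)=M^{-n^-}\psi(s^-)+M^{-n^+-\iota}\psi(s^+)\quad\text{at tuned markers}.
\]
The coefficients have sum at most $\frac12$. By the contraction principle, $\psi$ exists, is unique, and takes values in $[0,1]$. Put
\[
v(s)=\begin{cases}M^{-n^-}&\text{if $s$ is tuned},\\
M^{-2n^-}\psi(s^-)+M^{-2n^+}\psi(s^+)&\text{if $s$ is a defect}.\end{cases}
\]
Then $\phi=\psi$ solves, at every marker, the equation
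\begin{equation}\label{eq:jacobi}
v(s)\phi(s)=M^{-2n^-}\phi(s^-)+M^{-2n^+}\phi(s^+).
\end{equation}
With $D=\diag(M^2,M^{-2})$, define
\[
\A_\iota(x)=D\ \text{ if }x_0\ne*,\qquad
\A_\iota(x)=D\begin{pmatrix}v(0)&-1\\1&0\end{pmatrix}\ \text{ if }x_0=*.
\]
When $n^+<\infty$, equation \eqref{eq:jacobi} is equivalent to
\begin{equation}\label{eq:transfer}
\A_\iota^{n^+}(T^sx)\begin{pmatrix}\phi(s)\\M^{-2n^-}\phi(s^-)\end{pmatrix}
=\begin{pmatrix}\phi(s^+)\\M^{-2n^+}\phi(s)\end{pmatrix}.
\end{equation}

\subsection{H\"older continuity}
Let $x,x'$ agree on $[-m,m]$, where $m\ge4$ and $x_0=*$. We show that their values of $v(0)$ differ by at most $M^{-m/8}\le2^{-\beta m}$. Put $I=(-m/4,m/4)$. If $0$ is the only marker in $I$, both values lie in $[0,M^{-m/4}]$.

Otherwise, each marker in $I$ has an adjacent gap shorter than $m/2$. The coordinates in $[-m,m]$ then determine whether it is tuned and, if so, both its gaps. So the two values agree if $0$ is tuned.

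If $0$ is a defect, iterate the equation for $\psi$. This writes $v(0)$ as a sum over walks that start at $0$, move between neighboring markers, and stop on first arrival at a defect. The weight of a walk is the product of the weights of its steps, and a step of length $n$ has weight in $(0,M^{-n}]$. Walks that stay in $I$ contribute equally for $x$ and $x'$. A walk with $t$ steps that leaves $I$ has total length at least $\max\{t,m/4\}$. So these walks contribute at most
\[
\sum_{t\ge1}2^tM^{-t/2-m/8}\le M^{-m/8}.
\]

\subsection{Exponents}
Let $x\in\Sigma$, and write its exponents as $(a,-a)$ when they exist. There are three cases.

\smallskip\noindent\emph{Case 1: there are finitely many positive markers.} Then $a=2\lambda$.

\smallskip\noindent\emph{Case 2: there are infinitely many positive defects.} By \eqref{eq:transfer} with $\phi=\psi$, some orbit of vectors has length in $[1,2]$ at infinitely many positive times. If the exponents exist, Lemma \ref{lem:reg} forces $a=0$.

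\smallskip\noindent\emph{Case 3: there are infinitely many positive markers, and all but finitely many are tuned.} Then \eqref{eq:jacobi} eventually reads
\[
\phi(s^+)=M^{n^++\iota}\phi(s)-M^{2\iota}\phi(s^-).
\]

Suppose $\iota=0$. The gaps are eventually equal to some $n$, and $a=a_n$, where $2\cosh(na_n)=M^n$. We have $a_n<\lambda$ and $a_n\to\lambda$. So none of the three cases gives $a=\lambda$, and $E(\alpha)=\emptyset$. Now place markers $n$-periodically with a uniformly random phase, and fill the other sites independently and uniformly with $0$ and $1$. This gives an ergodic measure with top exponent $a_n$ and entropy $(1-\frac1n)\log2$. Thus $H(\alpha)\ge\log2$.

Suppose $\iota=1$. The gaps eventually increase by one at each marker. At tuned markers, every solution satisfies
\[
|\phi(s^+)|\le2M^{n^++1}\max\{|\phi(s)|,|\phi(s^-)|\}.
\]
If $0\le\phi(s^-)\le\phi(s)$, then also $\phi(s^+)\ge M^{n^+}\phi(s)$, because $n^+\ge2$. Up to time $t$ there are $O(\sqrt t)$ markers, and the gaps have length $O(\sqrt t)$. Hence $\log\|\A_1^t(x)\|=\lambda t+O(\sqrt t)$, and $x\in E(\alpha)$. Fixing the markers and choosing the other symbols freely shows that $\htop(E(\alpha))\ge\log2$.

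For $\iota=1$, the points of Case 3 contain markers, but with frequency zero. So they form a null set for every ergodic measure. By Cases 1 and 2, every ergodic measure has top exponent $0$ or $2\lambda$. \qed

\section{Multifractal formalism of Anosov diffeomorphisms and repellers}\label{sec:D}

We prove Theorem \ref{thmD}. Let $f$ denote the map. A Markov partition of small diameter gives a H\"older semiconjugacy $\pi$ from a transitive subshift of finite type onto the system, whose fibers have at most $b$ points for some $b$ \cite{Bow75,PU}. The shift is one-sided in case (a) and two-sided in case (b). Choose $\beta$-H\"older orthonormal frames for the relevant bundle over the elements of the partition. In these frames, the derivative becomes a H\"older cocycle $\A$ with the same singular values.

In case (a), Theorem \ref{thmA} applies to $\A$ directly. In case (b), let $x,y$ have the same future. Then $\pi x$ and $\pi y$ lie on one local stable manifold. By H\"older continuity and exponential contraction,
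\begin{align*}
d(f^{lN}\pi x,f^{lN}\pi y)&\le C\prod_{i<l}\|D_{f^{iN}\pi x}f^N|_{E^s}\|,\\
\|\A^{lN}(y)^{-1}\|&\le C\prod_{i<l}\|\A^N(T^{iN}x)^{-1}\|.
\end{align*}
Also $\|\A(T^nx)-\A(T^ny)\|\le Cd(f^n\pi x,f^n\pi y)^\beta$. By \eqref{eq:anosov}, the quantity \eqref{eq:holbound} decays exponentially. So $\A$ has stable holonomies, and Theorem \ref{thmA} again applies.

It remains to pass from the shift to the manifold. Every ergodic measure of $f$ has an ergodic lift. The map $\pi_*$ preserves exponents, and it preserves entropy because $\pi$ is finite-to-one. The level sets of $\A$ are the preimages of those of the derivative. So it suffices to show that $\htop(T,\pi^{-1}Y)=\htop(f,Y)$ for every set $Y$.

The inequality $\ge$ holds for any factor map. For the converse, fix $m$. By compactness, there is $\vep>0$ such that the preimage of every ball of radius $\vep$ meets at most $b$ cylinders of length $m$. The preimage of a Bowen ball $B_n(x,\vep)$ then meets at most $b^{\lceil n/m\rceil}$ cylinders of length $n$. Hence $\htop(T,\pi^{-1}Y)\le\htop(f,Y)+\frac1m\log b$. Letting $m\to\infty$ completes the proof. \qed

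\begin{thebibliography}{99}
\bibitem{BJKR} B. B\'ar\'any, T. Jordan, A. K\"aenm\"aki and M. Rams, \emph{Birkhoff and Lyapunov spectra on planar self-affine sets}, Int. Math. Res. Not. IMRN (2021), no. 10.
\bibitem{BM} B. B\'ar\'any and R. Mohammadpour, \emph{Hausdorff spectrum of Lyapunov exponents for higher-dimensional self-affine systems}, arXiv:2609.19309.
\bibitem{BG} L. Barreira and K. Gelfert, \emph{Multifractal analysis for Lyapunov exponents on nonconformal repellers}, Comm. Math. Phys. 267 (2006).
\bibitem{BSS} L. Barreira, B. Saussol and J. Schmeling, \emph{Higher-dimensional multifractal analysis}, J. Math. Pures Appl. 81 (2002).
\bibitem{BGa} J. Bochi and E. Garibaldi, \emph{Extremal norms for fiber-bunched cocycles}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem{BGo} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009).
\bibitem{BMo} J. Bochi and I. D. Morris, \emph{Equilibrium states of generalised singular value potentials and applications to affine iterated function systems}, Geom. Funct. Anal. 28 (2018).
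\bibitem{BoV} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem{BV} C. Bonatti and M. Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{Bow73} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. 184 (1973).
\bibitem{Bow75} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{BS} E. Breuillard and C. Sert, \emph{The joint spectrum}, J. London Math. Soc. 103 (2021).
\bibitem{Bu} C. Butler, \emph{Discontinuity of Lyapunov exponents near fiber bunched cocycles}, Ergodic Theory Dynam. Systems 38 (2018).
\bibitem{CFH} Y. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008).
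\bibitem{CPZ} Y. Cao, Y. Pesin and Y. Zhao, \emph{Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure}, Geom. Funct. Anal. 29 (2019).
\bibitem{DGR} L. J. D\'iaz, K. Gelfert and M. Rams, \emph{Entropy spectrum of Lyapunov exponents for nonhyperbolic step skew-products and elliptic cocycles}, Comm. Math. Phys. 367 (2019).
\bibitem{FFW} A. Fan, D.-J. Feng and J. Wu, \emph{Recurrence, dimension and entropy}, J. London Math. Soc. 64 (2001).
\bibitem{Fe} D.-J. Feng, \emph{Lyapunov exponents for products of matrices and multifractal analysis. Part II: General matrices}, Israel J. Math. 170 (2009).
\bibitem{FH} D.-J. Feng and W. Huang, \emph{Lyapunov spectrum of asymptotically sub-additive potentials}, Comm. Math. Phys. 297 (2010).
\bibitem{FK} D.-J. Feng and A. K\"aenm\"aki, \emph{Equilibrium states of the pressure function for products of matrices}, Discrete Contin. Dyn. Syst. 30 (2011).
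\bibitem{FS} D.-J. Feng and P. Shmerkin, \emph{Non-conformal repellers and the continuity of pressure for matrix cocycles}, Geom. Funct. Anal. 24 (2014).
\bibitem{Ka} B. Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. 173 (2011).
\bibitem{Moh22} R. Mohammadpour, \emph{Lyapunov spectrum properties and continuity of the lower joint spectral radius}, J. Stat. Phys. 187 (2022).
\bibitem{Moh25} R. Mohammadpour, \emph{Entropy spectrum of Lyapunov exponents for typical cocycles}, J. Dynam. Differential Equations 37 (2025).
\bibitem{Moh23} R. Mohammadpour, \emph{Restricted variational principle for Lyapunov exponents of typical one-step cocycles}, arXiv:2301.01721.
\bibitem{MV} R. Mohammadpour and P. Varandas, \emph{Multifractal formalism for Lyapunov exponents of fiber-bunched linear cocycles}, arXiv:2503.17045.
\bibitem{Pa} K. Park, \emph{Quasi-multiplicativity of typical cocycles}, Comm. Math. Phys. 376 (2020).
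\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge University Press, 2010.
\bibitem{Ru} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 50 (1979).
\end{thebibliography}
\end{document}
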